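\documentclass[oneside]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assume}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Calder\'on problem with piecewise smooth conductivities]{On uniqueness for the anisotropic Calder\'on problem with piecewise smooth conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inverse conductivity problem in dimension $n\geq3$ for a matrix-valued conductivity which may jump across unknown interfaces. We show that measurements on any open part of the boundary determine a piecewise smooth conductivity up to a bi-Lipschitz change of variables. The interfaces may meet, form corners or cusps, and accumulate, on a set of zero $(n-1)$-dimensional measure. The proof uses an observation of Ball, Capdeboscq and Tsering-Xiao: coefficients can be altered wherever a solution is known to vanish. This reduces the problem to a local form of the recent uniqueness theorem for smooth metrics, which we then prove.
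\end{abstract}
\maketitle

\section{Introduction}

Let a body occupy a bounded connected Lipschitz domain $\Omega\subset\R^n$, $n\geq3$. Its conductivity is a real symmetric matrix $\gamma\in L^\infty(\Omega)^{n\times n}$ such that, for some $0<\alpha\leq\beta$,
\begin{equation}\label{eq:ell}
\alpha|v|^2\leq\gamma(x)v\cdot v\leq\beta|v|^2\quad\text{for all }v\in\R^n\text{ and a.e. }x.
\end{equation}
A voltage $\phi\in H^{1/2}(\partial\Omega)$ induces the potential $u_\phi\in H^1(\Omega)$ given by
\[
\dv(\gamma\nabla u_\phi)=0\text{ in }\Omega,\qquad u_\phi=\phi\text{ on }\partial\Omega.
\]
Measurements are made on a non-empty open set $\Gamma\subset\partial\Omega$, and consist of the form
\[
\Lambda_\gamma(\phi,\phi')=\int_\Omega\gamma\nabla u_\phi\cdot\nabla u_{\phi'}\,dx,
\qquad\operatorname{supp}\phi\cup\operatorname{supp}\phi'\subset\Gamma .
\]
If $F$ is a bi-Lipschitz map of $\bar\Omega$ onto itself which fixes every point of $\Gamma$, then $\gamma$ and
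\[
F_*\gamma=\frac{dF\,\gamma\,dF^T}{|\det dF|}\circ F^{-1}
\]
give the same measurements. In terms of the metric $g=(\det\gamma)^{1/(n-2)}\gamma^{-1}$, potentials are harmonic functions, and $\gamma_2=F_*\gamma_1$ means $g_1=F^*g_2$. In particular, this relation and \eqref{eq:ell} bound $dF$ and its inverse in terms of $\alpha$, $\beta$ and $n$.

The question addressed here is whether such changes of variables are the only obstruction to uniqueness for a composite body, whose constituents are anisotropic and whose internal geometry is unknown. For a ball $B$ centred at the origin we write $B^\pm=B\cap\{\pm x_n>0\}$. Smooth always means $C^\infty$. A smooth chart which maps a neighbourhood of $x\in\Omega$ onto $B$, and $x$ to $0$, is \emph{adapted} to $\gamma$ if, in this chart, $\gamma$ agrees a.e.\ on each of $B^+$ and $B^-$ with a positive definite matrix which is smooth on the whole of $B$. For $x\in\Gamma$ we ask that $\Omega$ correspond to $B^+$, and impose the condition on $B^+$ only. A point is \emph{regular} if it has an adapted chart. The regular points form a relatively open set.

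\begin{assume}\label{A}
The points of $\Omega\cup\Gamma$ which are not regular form a set of zero Hausdorff measure $\mathcal H^{n-1}$.
\end{assume}

\begin{prop}
Let $\bar\Omega=\bigcup_i\bar\Omega_i$, where the sub-domains $\Omega_i$ are disjoint and finite in number, and let $\gamma$ agree on each of them with a matrix which is smooth on $\R^n$. Suppose that each of the sets $\Omega$, $\Omega_i$ is, near $\mathcal H^{n-1}$-almost every point of its boundary, one side of a smooth hypersurface. Then Assumption~\ref{A} holds.
\end{prop}
\begin{proof}
Points of the sub-domains are regular. Let $x\in\partial\Omega_i$ belong to none of the exceptional sets. Each sub-domain whose closure contains $x$ has density $1/2$ at $x$, and near $x$ these sub-domains fill $\Omega$ up to a null set. There are therefore two of them if $x\in\Omega$, and one if $x\in\partial\Omega$. A small chart which flattens $\partial\Omega_i$ in the first case, or $\partial\Omega$ in the second, is adapted.
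\end{proof}

Thus polyhedral meshes, polycrystals with curved grain boundaries, and inclusions which touch each other or the boundary are all allowed. Assumption~\ref{A} also allows infinitely many concentric shells shrinking to a point. It excludes jumps across shells which accumulate on a sphere, and jumps across a nowhere smooth interface.

\section{Main result}

We prove the following theorem.

\begin{thm}\label{thm:main}
Let $\gamma_1$ and $\gamma_2$ satisfy \eqref{eq:ell} and Assumption~\ref{A}. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_2=F_*\gamma_1$ for a bi-Lipschitz map $F$ of $\bar\Omega$ onto itself which fixes every point of $\Gamma$.
\end{thm}

The problem goes back to Calder\'on \cite{Cal}. In the plane it was solved for bounded measurable conductivities in \cite{APL}. For $n\geq3$ it was solved for analytic metrics in \cite{LeU,LaU,LTU}, and for smooth metrics in the recent preprint \cite{OA1}. According to \cite{OA2}, uniqueness fails for $n=3$ if \eqref{eq:ell} alone is assumed. The study of discontinuous conductivities began with the scalar results of \cite{KV,Isa}, which already proceed from the boundary inwards. The anisotropic results known to us concern special classes, such as piecewise constant matrices on a known or layered partition \cite{AHG,AHGS}, or piecewise polynomial matrices on a known partition \cite{Car}. Piecewise smooth metrics on polyhedra were recovered in \cite{KK}, but from boundary spectral data, that is, from all frequencies. In Theorem~\ref{thm:main} the data are static, the pieces are arbitrary smooth matrices, and no relation between the two sets of interfaces is assumed.

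Ball, Capdeboscq and Tsering-Xiao \cite{BCT} obtained unique continuation for piecewise regular Maxwell systems as follows. Once a field vanishes on one side of an interface, the coefficients on that side can be replaced by an extension of those on the other side, and the interface disappears. We apply this idea to the difference between the potentials of two media. Where the media have been identified this difference vanishes, and both conductivities can be changed at once without destroying the equality of the data.

We use freely the unique continuation property of second order elliptic equations with smooth real coefficients \cite{Aro}. We also need boundary determination.

\begin{lem}[\cite{LeU}]\label{lem:LU}
Let $g$ be a smooth metric on a compact manifold with boundary of dimension $n\geq3$. The Dirichlet-to-Neumann map $\phi\mapsto\partial_\nu u_\phi\,dS_g$ is a pseudodifferential operator. Its complete symbol over a boundary chart determines the Taylor series of $g$, in boundary normal coordinates, at each point of that chart.
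\end{lem}

By a \emph{Green kernel} for a smooth metric $g$ on $B$ we mean a symmetric function $G\in L^1_{\rm loc}(B\times B)$ with $-\Delta_gG(\cdot,y)=\delta_y$. On a smaller ball, $G$ differs from the Dirichlet Green function by a function which is harmonic in each variable, hence smooth.

\begin{thm}\label{thm:local}
Let $g_1,g_2$ be smooth metrics on $B\subset\R^n$, $n\geq3$, with Green kernels $G_1,G_2$. Suppose that $g_1=g_2$ in $B^-$ and $G_1=G_2$ in $B^-\times B^-$. Then near $0$ there is a diffeomorphism $\Theta$, equal to the identity for $x_n\leq0$, such that $\Theta^*g_2=g_1$.
\end{thm}

When the $G_j$ are Dirichlet Green functions of smooth compact manifolds, this is the local metric extension theorem of \cite[Section 3]{OA1}. Our media have further interfaces away from the point considered, so that statement does not apply. We prove Theorem~\ref{thm:local} in Section~\ref{sec:smooth}.

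We first move the data to the interior. Choose a small ball $B_*$, centred at a point of $\Gamma$ which is regular for both conductivities, with $\bar B_*\cap\partial\Omega\subset\Gamma$. Put $M=\Omega\cup B_*$ and $W_0=B_*\setminus\bar\Omega$, and extend both $\gamma_j$ by the identity matrix in $W_0$. Then $M$ is a Lipschitz domain. Let $R_j$ be the set of points of $M$ which are regular for $\gamma_j$. Since $\mathcal H^{n-1}(M\setminus R_j)=0$, the open set $R_j$ is connected.

Let $u^j_\rho\in H^1_0(M)$ solve $-\dv(\gamma_j\nabla u^j_\rho)=\rho$, and let $G_j$ be the corresponding Green function. It is symmetric, positive, and comparable to $|x-y|^{2-n}$ near each point of the diagonal, and $u^j_\rho\in C(\bar M)$ if $\rho$ is bounded \cite{LSW}. For $\rho\in C^\infty_c(W_0)$, replace $u^1_\rho$ in $\Omega$ by the $\gamma_2$-potential with the same trace. As $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, the result satisfies the weak formulation which defines $u^2_\rho$. Hence
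\begin{equation}\label{eq:cap}
G_1=G_2\quad\text{in }W_0\times W_0.
\end{equation}

\begin{defn}
A matching on an open set $W\subset M$ is an injective, locally bi-Lipschitz map $F:W\to M$ such that $F_*\gamma_1=\gamma_2$ in $F(W)$ and $G_1(x,y)=G_2(F(x),F(y))$ for all distinct $x,y\in W$.
\end{defn}

There are three steps in the proof of Theorem~\ref{thm:main}. We show that conductivities can be altered on the domain of a matching, we use this to cross one interface, and we then exhaust the body.

\begin{prop}\label{prop:replace}
{\rm(i)} A weak solution of $\dv(\gamma_j\nabla u)=0$ in a connected open subset of $R_j$ which vanishes in a ball vanishes identically.

{\rm(ii)} Let $F$ be a matching on $W$. Let $\hat\gamma_1$ be any bounded, symmetric, uniformly positive definite matrix equal to $\gamma_1$ outside $W$. Put $\hat\gamma_2=F_*\hat\gamma_1$ in $F(W)$ and $\hat\gamma_2=\gamma_2$ elsewhere. Then $F$ is a matching for $\hat\gamma_1$ and $\hat\gamma_2$.
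\end{prop}
\begin{proof}
Part (i) is the argument of \cite{BCT}. Take an adapted chart at a limit point of the interior of $\{u=0\}$. Then $u$ vanishes on an open subset of one half-ball, hence on that half-ball. So $u$ solves in all of $B$ the equation with the smooth coefficient of the other half-ball, and $u=0$ in $B$.

For (ii), take $\rho\in C_c^\infty(W)$ and $\mathbf f\in L^2(W)^n$, extended by zero. Put
\[
F_*\rho=\frac{\rho}{|\det dF|}\circ F^{-1},\qquad F_*\mathbf f=\frac{dF\,\mathbf f}{|\det dF|}\circ F^{-1},
\]
and let $u^1,u^2\in H^1_0(M)$ solve
\[
-\dv(\gamma_1\nabla u^1)=\rho+\dv\mathbf f,\qquad-\dv(\gamma_2\nabla u^2)=F_*\rho+\dv F_*\mathbf f .
\]
We claim that $u^1-u^2\circ F=0$ in $W$. If $\mathbf f\in C^\infty_c(W)^n$, then $\dv F_*\mathbf f=F_*\dv\mathbf f$, and the claim follows from the equality of the Green functions. It follows in general by density, since $F_*$ is bounded on $L^2$.

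Now let $\hat u^j$ be the solutions for $\hat\gamma_j$ with sources $\rho$ and $F_*\rho$, and choose $\mathbf f=(\hat\gamma_1-\gamma_1)\nabla\hat u^1$. Then $u^1=\hat u^1$. By the claim $F_*\mathbf f=(\hat\gamma_2-\gamma_2)\nabla u^2$, so $u^2=\hat u^2$. Thus $\hat u^1=\hat u^2\circ F$ in $W$ for every $\rho$, as required.
\end{proof}

\begin{prop}\label{prop:cross}
Let $F$ be a matching on the half-ball $B^-$ of a chart adapted to $\gamma_1$ at $p_1\in M$. Suppose that $F$ is continuous up to $\{x_n=0\}$, that $p_2=F(p_1)\in M$, and that either
\begin{itemize}
\item[(a)] $\gamma_2$ is smooth near $p_2$, or
\item[(b)] in a chart adapted to $\gamma_2$ at $p_2$, $F$ maps $\{x_n<0\}$ into $\{x_n<0\}$ and $\{x_n=0\}$ into $\{x_n=0\}$, near $p_1$.
\end{itemize}
Then near $p_1$ there is a bi-Lipschitz map $\tilde F$, equal to $F$ for $x_n<0$, with $\tilde F_*\gamma_1=\gamma_2$.
\end{prop}
\begin{proof}
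We shrink $B$ whenever necessary. In $B^-$ the map $F$ is smooth, since it pulls back harmonic coordinates to harmonic functions. The transformation law of the Christoffel symbols expresses its second derivatives as a smooth function of $(x,F,dF)$. As $dF$ and its inverse are bounded, all derivatives of $F$ are bounded, and $F$ extends to a diffeomorphism near $p_1$. We use the extension to transport the chart at $p_1$ to $p_2$. In both cases the new chart is adapted to $\gamma_2$, and $F$ is now the identity on $B^-$.

Let $D\subset B^-$ be a smooth convex domain with $\bar D\subset B$, whose boundary contains a neighbourhood of $0$ in $\{x_n=0\}$. Regard $D$ as a subset of each medium, and put
\[
\mathcal E_j(\phi)=\min\Big\{\int_{M\setminus D}\gamma_j\nabla u\cdot\nabla u\,dx:\ u\in H^1_0(M),\ u=\phi\text{ on }\partial D\Big\}.
\]
The expression $\int_D\gamma_j\nabla u\cdot\nabla u+\mathcal E_j(u|_{\partial D})$ is the square of an equivalent Hilbert norm on $H^1(D)$. The squared dual norm of $\rho\in C_c^\infty(D)$ is $\iint G_j(x,y)\rho(x)\rho(y)$, which does not depend on $j$. Since $C_c^\infty(D)$ is dense in the dual of $H^1(D)$, we obtain $\mathcal E_1=\mathcal E_2$.

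Let $D^+\subset B^+$ be the mirror image of $D$, and let $\phi$ be supported near $0$. The minimiser above and the $g_j$-harmonic function in $D^+$ with trace $\phi$ differ by a solution which vanishes on the flat part of $\partial D^+$, and is therefore smooth up to it. So the difference of the two Dirichlet-to-Neumann maps of $D^+$, cut off near $0$, sends $H^{1/2}$ into $C^\infty$, and their symbols agree near $0$.

In the $j$-th chart, replace the coordinates in $B^+$ by boundary normal coordinates for $g_j$, and keep those in $B^-$. The new charts are bi-Lipschitz, so they preserve weak solutions and Green functions. By Lemma~\ref{lem:LU}, the restrictions of $g_1$ and $g_2$ to $B^+$ now have the same Taylor series along $\{x_n=0\}$. Extend $g_1|_{B^+}$ smoothly to a small half-ball in $B^-$, and replace both metrics there by this extension. Both become smooth near $0$. By Proposition~\ref{prop:replace}(ii), their Green functions still agree in $B^-\times B^-$. Theorem~\ref{thm:local} gives an isometry $\Theta$ of the modified metrics near $0$. Since $\Theta$ is the identity for $x_n\leq0$, it is also an isometry of the original metrics, and we take $\tilde F=\Theta$.
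\end{proof}

It remains to pass from the local statement to the global one. As in \cite{LTU,LLS,OA1}, we label points by the values of potentials.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a ball $U$ with $\bar U\subset W_0$, and put $I_j(x)=(u^j_\rho(x))_{\rho\in C_c^\infty(U)}$. The map $I_j$ is continuous on $\bar M$ for the product topology, and vanishes exactly on $\partial M$. It is injective on $M$. Indeed, if $I_j(x)=I_j(x')$, then $G_j(x,\cdot)=G_j(x',\cdot)$ in $U$, hence in $R_j\setminus\{x,x'\}$ by Proposition~\ref{prop:replace}(i), and the two poles coincide. By compactness of $\bar M$, it follows that $F=I_2^{-1}\circ I_1$ is a homeomorphism between two relatively closed subsets $C_1,C_2$ of $M$. By \eqref{eq:cap} it is the identity on $W_0$.

Consider the open set of points $x\in R_1$ near which $F$ is defined, is bi-Lipschitz, takes values in $R_2$, and satisfies $F_*\gamma_1=\gamma_2$. Let $W$ be its component containing $W_0$. Then $W'=F(W)$ is the corresponding set for $F^{-1}$, and $F$ maps $M\cap\partial W$ onto $M\cap\partial W'$. For $x\in W$, the function $G_1(x,\cdot)-G_2(F(x),F(\cdot))$ is a solution in $W\setminus\{x\}$ which vanishes in $U\setminus\{x\}$. Hence $F$ is a matching on $W$. We claim that
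\begin{equation}\label{eq:frontier}
\text{no point }p\in R_1\cap\partial W\text{ satisfies }F(p)\in R_2.
\end{equation}

Let $p$ be such a point. Proposition~\ref{prop:cross} cannot apply at $p$ with $B^-\subset W$. If it did, Proposition~\ref{prop:replace}(i) would give $I_1=I_2\circ\tilde F$ near $p$, so that $\tilde F=F$ and $p\in W$. We distinguish three cases.

Suppose first that $\gamma_1$ is smooth near $p$ and $\gamma_2$ near $F(p)$. The largest ball in $W$ centred at a point of $W$ close to $p$ touches $\partial W$ at a point with the same properties. There, Proposition~\ref{prop:cross}(a) applies in a chart which flattens the sphere, a contradiction.

Suppose next that $\gamma_2$ is smooth near $F(p)$. By the first case, $\partial W\subset\{x_n=0\}$ in a small adapted chart at $p$. One of the two half-balls then lies in $W$, and Proposition~\ref{prop:cross}(a) applies again. By symmetry, $\gamma_1$ cannot be smooth near $p$ either.

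In the remaining case, take small adapted charts at $p$ and $F(p)$. By what precedes, $\partial W$ and $\partial W'$ lie in the hyperplanes $\{x_n=0\}$. If both half-balls at $p$ lie in $W$, then by invariance of domain both half-balls at $F(p)$ lie in $W'$, and conversely. In that event $F$ and $F^{-1}$ are continuous with bounded gradients off a hyperplane, hence Lipschitz, and $p\in W$. Otherwise $W$ and $W'$ each coincide locally with one half-ball, and Proposition~\ref{prop:cross}(b) applies. This proves \eqref{eq:frontier}.

For each $k\geq1$, cover $M\setminus R_2$ by balls $B(x_{ki},r_{ki})$ with $\sum_ir_{ki}^{n-1}<2^{-k}$, and put
\[
w=\sum_{k,i}r_{ki}^{-1}\mathbf 1_{B(x_{ki},2r_{ki})}.
\]
Then $w\in L^1(\R^n)$, while $\int w\,ds=\infty$ along every non-constant rectifiable curve ending in $M\setminus R_2$. Since $F$ is injective and $dF^{-1}$ is bounded, $w\circ F\in L^1(W)$. Thus almost every line $L$ parallel to a coordinate axis misses $M\setminus R_1$ and satisfies $\int_{L\cap W}w\circ F<\infty$. If a component of $L\cap W$ had an endpoint $p\in M$, then $F(p)\notin R_2$ by \eqref{eq:frontier}. As $dF$ is bounded, the last integral would be infinite.

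So each component of $L\cap M$ lies in $W$ or misses it. This gives $\nabla\mathbf 1_W=0$ in $M$, so $W$ has full measure and $C_1=M$. Moreover $F$ is Lipschitz, with a uniform constant, on the segments which lie in $W$. Therefore $F\in W^{1,\infty}(M)^n$, and $F$ is Lipschitz on $\bar M$. The same holds for $F^{-1}$. Since $F$ fixes $\bar W_0$ pointwise, it maps $\bar\Omega$ onto itself.

Finally, let $\phi$ be a Lipschitz function supported in $\Gamma$, with potentials $u^1_\phi,u^2_\phi$ in $\Omega$. The solution $u^1_\phi-u^2_\phi\circ F$ has zero Cauchy data on $B_*\cap\partial\Omega$. Its extension by zero is a solution in $M$, and vanishes by Proposition~\ref{prop:replace}(i). Hence $\phi=\phi\circ F$ on $\partial\Omega$ for all such $\phi$, and $F$ fixes every point of $\Gamma$.
\end{proof}

\section{The case of coefficients which are smooth near one point}\label{sec:smooth}

In this section we prove Theorem~\ref{thm:local}. The strategy is that of \cite{OA1}, and we claim no novelty for it. One continues a mixed Green kernel towards the diagonal, represents the resulting transfer of harmonic functions by a density on small spheres, estimates the density through spherical harmonics, and lets the spheres shrink. Continuation of this kind is also used in \cite{CJLT}. The argument below uses the metrics only near $0$, and quotes no result from these two papers.

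We write $g=g_1$, and may assume that $g(0)$ is Euclidean. For $\rho\in C^\infty_c(B^-)$, the functions $u=G_1\rho$ and $u'=G_2\rho$ agree in $B^-$, and are harmonic near $0$ for $g$ and $g_2$ respectively. We call $(u,u')$ a \emph{pair}. The $2$-jets at $0$ of the functions $u$ fill the hyperplane $\{\Delta_gu(0)=0\}$, by an argument of Malgrange \cite{Mal}. Indeed, let $\mu$ be a distribution of order at most two, supported at $0$, which annihilates them. Then $G_1\mu$ vanishes in $B^-$, hence in $B\setminus\{0\}$. Since $-\Delta_gG_1\mu=\mu$ has order at most two, $G_1\mu$ is a multiple of $\delta_0$, and $\mu$ is a multiple of $\Delta_g\delta_0$.

We can therefore choose $n$ pairs which form two systems of coordinates $\xi,\xi'$ near $0$. The map $(\xi')^{-1}\circ\xi$ is the identity for $x_n\leq0$. After pulling back $g_2$ by it, we have $\xi=\xi'$. In the coordinates $\xi$ neither Laplacian has first order terms. With $c=n/\operatorname{tr}(gg_2^{-1})$ we thus have
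\[
c\,\Delta_{g_2}=\Delta_g+\sum_{k,l}h^{kl}\partial_{\xi^k}\partial_{\xi^l},\qquad h=c\,g_2^{-1}-g^{-1},
\]
where $h$ is trace-free for $g$ and vanishes for $x_n\leq0$. Choose finitely many pairs $(u_\nu,u'_\nu)$ such that the $\xi$-Hessians of the $u_\nu$ span the trace-free matrices at each point near $0$. Since $\sum h^{kl}\partial_{\xi^k}\partial_{\xi^l}u_\nu=c\,\Delta_{g_2}(u_\nu-u_\nu')$,
\begin{equation}\label{eq:h-pairs}
|h|\leq C\sum_\nu|\Delta_{g_2}(u_\nu-u'_\nu)|.
\end{equation}
It suffices to show that $h=0$ near $0$. Then $g_2=cg$. As the $\xi^k$ are harmonic for both metrics and $n\geq3$, $c$ is constant, and so $c=1$.

A \emph{product solution} is a function $V(x,y)$ which satisfies $L_1V=L_2V=0$, where $L_1=\Delta_g$ acts in $x$ and $L_2=\Delta_{g_2}$ in $y$. Since $L_1+L_2$ is elliptic, product solutions are smooth and have the unique continuation property. A smooth function $\varphi$ is a \emph{weight} for a metric at a point if $\nabla\varphi\neq0$ there and
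\begin{equation}\label{eq:weight}
\nabla^2\varphi(v_1,v_1)+\nabla^2\varphi(v_2,v_2)>0\quad\text{for all orthonormal }v_1,v_2\text{ with }v_1\parallel\nabla\varphi .
\end{equation}
This condition is open and conformally invariant. If it holds on a closed ball $\bar D$, H\"ormander's Carleman estimate \cite[Chapter VIII]{Ho1} gives $\|e^{\tau\varphi}u\|_{L^2}\leq\|e^{\tau\varphi}\Delta u\|_{L^2}$ for $u\in C_c^\infty(D)$ and all large $\tau$. Throughout, $\Phi(x,y)$ stands for $\varphi_1(x)+\varphi_2(y)$.

\begin{lem}\label{lem:hartogs}
Let $\varphi_j$ be a weight for $g_j$ on a closed ball $\bar D_j$, and put $D=D_1\times D_2$. Let $Z\subset\bar D$ be compact, and suppose that for some $c>0$ we have $\Phi<c$ on $Z$ and $\Phi<-c$ on $Z\cap\partial D$. If $V$ is a product solution in $D\setminus Z$, there is a product solution in $D\cap\{\Phi>-c\}$ which equals $V$ where $\Phi>c$.
\end{lem}
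\begin{proof}
Let $\zeta$ be smooth, equal to $0$ near $Z$ and to $1$ outside a compact neighbourhood $Z'$ of $Z$ in $\bar D$ which satisfies the same hypotheses as $Z$. Let $\chi\in C_c^\infty(D)$ equal $1$ near $Z'\cap\{\Phi\geq-c\}$. Put
\[
f_j=\chi L_j(\zeta V),\qquad f_{12}=L_2f_1-L_1f_2.
\]
Then $f_j\in C_c^\infty(D)$ is supported in $\{\Phi<c\}$ and equals $L_j(\zeta V)$ in $\{\Phi>-c\}$, while $f_{12}$ is supported in $\{\Phi\leq-c\}$.

By the Carleman estimate there is an operator $S_j^\tau$ of norm at most one on $L^2(D_j,e^{2\tau\varphi_j})$ such that $S^\tau_jL_ju=u$ for $u\in C^\infty_c(D_j)$. Operators which act in different variables commute, so for all large $\tau,\tau'$
\[
S_1^{\tau'}f_1-S_2^\tau f_2=S_1^{\tau'}S_2^\tau f_{12},\quad L_2S_1^\tau f_1=f_2+S_1^\tau f_{12},\quad L_1S_2^\tau f_2=f_1-S_2^\tau f_{12}.
\]
For $\tau'\in\{\tau,\tau+1\}$, each term containing $f_{12}$ is $O(e^{-c\tau})$ in $L^2(D,e^{2\tau\Phi})$. It is thus exponentially small on compact subsets of $\{\Phi>-c\}$. Hence $S_1^\tau f_1$ and $S_2^\tau f_2$ converge there in $L^2_{\rm loc}$, as $\tau\to\infty$ through the integers, to a common limit $w$ with $L_jw=f_j$. Since $\|e^{\tau\Phi}S^\tau_1f_1\|_{L^2}=O(e^{c\tau})$, we have $w=0$ where $\Phi>c$. The required solution is $\zeta V-w$.
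\end{proof}

Put $e=(e_n,e_n)\in\R^{2n}$, and let $B'$ be the ball concentric with $B$ of a quarter of its radius. Let $\mathcal O$ be the set of $z\in B'\times B'$ with the following property: there is a product solution on a convex open set, disjoint from the diagonal, which contains $z$ and a point $z-\tau e\in B^-\times B^-$ with $\tau\geq0$, and this solution equals $G_1$ in $B^-\times B^-$. Two such solutions agree near $z$, by unique continuation. Thus $\mathcal O$ is open and carries a well defined product solution $V$. Off the diagonal, $\mathcal O$ contains the points with $y_n<0$, where $V=G_1$, and those with $x_n<0$, where $V=G_2$. We put $Z=(B'\times B')\setminus\mathcal O$.

These definitions are preserved by the dilations $x\mapsto(x-x_*)/\ell$, applied to both variables, with $x_*\in\{x_n=0\}$. Let $Z_\infty$ be the set of all limits of sequences $z_k\in Z_k$, where $Z_k$ is a dilate of $Z$ whose parameters $x_*$ and $\ell$ tend to $0$. This set is closed, and invariant under dilations about $0$ and under simultaneous translations of $x$ and $y$ parallel to $\{x_n=0\}$. Off the diagonal it lies in $\{x_n\geq0,\ y_n\geq0\}$.

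\begin{lem}\label{lem:nomax}
Let $z^0=(x^0,y^0)$ with $x^0\neq y^0$. Let $\varphi_1$ and $\varphi_2$ be weights for $g$ at $x^0$ and for $g_2$ at $y^0$, with $e\cdot\nabla\Phi(z^0)<0$. Then $z^0$ is not a local maximum point of $\Phi|_Z$. The same holds for $Z_\infty$ and weights for the Euclidean metric.
\end{lem}
\begin{proof}
We treat $Z_\infty$; for $Z$ one takes constant sequences. Suppose that $z^0=\lim z_k$, $z_k\in Z_k$, is a local maximum point. Subtracting a constant and a small multiple of $|z-z^0|^2$, we may assume that the maximum is strict and equal to $0$. Take a small product $D$ of balls about $z^0$, and $\tau>0$ such that the segment $(z^0,z^0-\tau e]$ lies in $D\cap\{\Phi>0\}$. Choose $c>0$ with $\Phi<-c$ on $Z_\infty\cap\partial D$ and $\Phi(z^0-\tau e)>c$. The dilated metrics converge to the Euclidean one, so Lemma~\ref{lem:hartogs} applies to $Z_k\cap\bar D$ for large $k$. It continues $V$ along the segment from $z_k-\tau e$ to $z_k$. This contradicts $z_k\in Z_k$.
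\end{proof}

Our weights will come from distance functions. Suppose that the distance $d$ of some metric is smooth near $z^0$, and that at $z^0$
\begin{equation}\label{eq:hess}
\nabla^2d\big((v,w),(v,w)\big)\geq3\kappa\big(|v^\perp|^2+|w^\perp|^2\big),\qquad\kappa>0,
\end{equation}
where $\perp$ and $\parallel$ refer to the geodesic from $x^0$ to $y^0$. Choose $\varphi_1,\varphi_2$ so that $\nabla\Phi=\nabla d$ at $z^0$, each having there the covariant Hessian $v\mapsto\kappa(2|v^\perp|^2-|v^\parallel|^2)$. These are weights, the sum in \eqref{eq:weight} being equal to $\kappa$. Also $\Phi-d$ has a local maximum at $z^0$. So if $z^0$ is a local maximum point of $d$ on some set, it is one of $\Phi$.

\begin{prop}\label{prop:thin}
The set $Z_\infty$ is the diagonal.
\end{prop}
\begin{proof}
We first show that no off-diagonal point of $Z_\infty$ has $y_n=0$. Otherwise the closed cone $\{x:(x,0)\in Z_\infty\}$, which lies in a half-space, is not $\{0\}$. Some point $\bar x$ outside it then has a unique nearest point $x^0\neq0$ in it. The functions $\varphi_1=|x-\bar x|^{-1}$ and $\varphi_2=K|y+e_n|^{-1}$ are Euclidean weights. As $K\to\infty$, the maximum points of $\Phi$ on a small compact neighbourhood of $(x^0,0)$ in $Z_\infty$ tend to $(x^0,0)$, and $e\cdot\nabla\Phi<0$ at these points. This contradicts Lemma~\ref{lem:nomax}. By symmetry, no off-diagonal point has $x_n=0$.

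The distance $d$ of the hyperbolic metric $x_n^{-2}dx^2$ depends only on the direction of $(x'-y',x_n,y_n)$, where $x=(x',x_n)$. By the first step and compactness, $d$ attains a maximum on $Z_\infty\cap\{x_n,y_n>0\}$. If this maximum is positive, \eqref{eq:hess} holds by the second variation formula, and $e\cdot\nabla d<0$. This again contradicts Lemma~\ref{lem:nomax}.
\end{proof}

We now dilate about $0$ with a small parameter $\ell$, and keep the same notation. Write $B_a=B(0,a)$. On $B_4$, the metric $g$ is $C^2$-close to the Euclidean one, and all derivatives of $g$ and $h$ are bounded independently of $\ell$. For $s\geq1$ and $0<t_0\leq1/8$, put
\[
t=y_n+|y'|^2,\quad\vartheta=e^{-\lambda t_0}-e^{-\lambda t},\quad m=\frac{\log(1+e^{s\vartheta})}{s},\quad r=r_0m^p,\quad\tilde g=r^{-2}g.
\]
The constants $\lambda$, $p$, $r_0$, $\ell$, $t_0$ will be fixed in this order, the first two large and the others small. As $s\to\infty$, $m$ decreases to $\max(\vartheta,0)$, so $r\to0$ in the neighbourhood $\{t<t_0\}$ of the origin. Theorem~\ref{thm:local} will therefore follow if we prove, for every $s\geq1$, that
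\begin{equation}\label{eq:boot}
|h|\leq r^{(n+1)/2}\quad\text{in }\bar B_3.
\end{equation}

As a function of $\vartheta\leq1$, $\log m$ is concave, its first derivative is at least $1/4$, and its $k$-th derivative is $O(m^{-k})$, uniformly in $s$. Hence $a=d(\log r)/dt$ satisfies $da/dt\leq-\lambda a$. Given $\lambda$, we take $p\geq2n+8$ so large that $a\geq\lambda$ in $B_4$. The sectional curvatures of a plane $\Pi$ for $\tilde g$ and $g$ are related by
\[
r^{-2}\tilde K(\Pi)=K(\Pi)+\operatorname{tr}_\Pi\nabla^2\log r-|(\nabla\log r)^{\Pi^\perp}|^2\leq C(1+a)-\lambda a|\nabla t|^2 ,
\]
with $C$ depending only on $n$. We fix $\lambda\geq1$ so large that
\begin{equation}\label{eq:curv}
\tilde K\leq-r^2\quad\text{and}\quad\partial_n\tilde g=r^{-2}(\partial_ng-2ag)<0.
\end{equation}

Until further notice, constants do not depend on $s,t_0,r_0,\ell$, and $r_0$ is small. We have $|\partial^\alpha\log r|\leq C_\alpha r^{-|\alpha|/p}$ for $\alpha\neq0$. Also $r$ is comparable to $r(y)$ on the ball of radius $\varrho=r(y)^{1/p}$ about $y$, because $|\nabla m|\leq C$. Put $\delta=r^{1-1/p}$. In the coordinates $(x-y)/r(y)$, the $k$-th derivatives of $\tilde g$ are $O(\delta^k)$ on bounded sets. Thus $\tilde g$-balls of bounded radius are nearly Euclidean.

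Comparison of a smooth function $w$ with its Taylor polynomial gives, for $k>|\alpha|$,
\begin{equation}\label{eq:interp}
|\partial^\alpha w(y)|\leq C_k\varrho^{-|\alpha|}\big(\varrho^{-n/2}\|w\|_{L^2(B(y,\varrho))}+\varrho^k\|w\|_{C^k}\big).
\end{equation}
In particular, \eqref{eq:boot} implies $|\partial^\alpha h|\leq C_\alpha r^{(n+1)/2-|\alpha|/p}$ in $B_2$. With $\omega=r^{(n-2)/2}$, the conformal transformation law of the Laplacian gives
\[
\tilde L:=r^2\omega\Delta_g\omega^{-1}=\Delta_{\tilde g}+q,\qquad
\tilde L':=r^2\omega c\,\Delta_{g_2}\omega^{-1}=\tilde L+\sum_{j=0}^2c_j\cdot\tilde\nabla^j,
\]
where $q=-\omega^{-1}\Delta_{\tilde g}\omega$ and the tensors $c_j$ are linear in $h$. Let $\tilde R$ be the curvature tensor of $\tilde g$. When \eqref{eq:boot} holds we have, in $\tilde g$-norms and for all $k\geq0$,
\begin{equation}\label{eq:sizes}
|\tilde\nabla^k\tilde R|+|\tilde\nabla^kq|\leq C_k\delta^{2+k}\text{ in }B_3,\qquad|\tilde\nabla^kc_j|\leq C_kr^{(n+1)/2}\delta^k\text{ in }B_2.
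\end{equation}
Note that $r^{(n+1)/2}\leq r^2\leq\delta^2$.

We next differentiate averages over $\tilde g$-spheres of radius one. Let $b$ denote a $\tilde g$-orthonormal frame at $y\in B_2$. We regard functions on the unit sphere bundle as equivariant functions $f(b,\theta)$, $\theta\in S^{n-1}$, and write $\|\cdot\|$ for the $L^2$ norm on that bundle. Let $H_1,\dots,H_n$ be the canonical horizontal vector fields on the frame bundle. They are skew-adjoint, commute with every fixed operator in $\theta$, and act on tensors as covariant derivatives. On $f$ and its $H$-derivatives, $[H_i,H_j]$ acts as a first order operator in $\theta$, together with a rotation of indices, with coefficients linear in $\tilde R$.

Let $\tilde Lu=0$ near the closed unit $\tilde g$-ball about $y$, and put $U(b,\theta)=u(\exp_yb\theta)$. Then $H_iU=du(J_i(1))$, where $J_i$ is the Jacobi field with $J_i(0)=be_i$ and $J_i'(0)=0$. The Dirichlet problem for $\tilde L$ in the ball is well posed, so this can be written $H_iU=K_i(b)U$ for an operator $K_i(b)$ on $S^{n-1}$. Put $A_i=K_i^*$ and $\mathcal D_i=H_i+A_i$. Then
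\begin{equation}\label{eq:P}
H_i\int fU\,d\theta=\int(\mathcal D_if)U\,d\theta,\qquad\tilde L'\int fU\,d\theta=\int(Pf)U\,d\theta,
\end{equation}
where
\[
P=\sum_i\mathcal D_i^2+q+\sum_{j=0}^2c_j\cdot\mathcal D^j.
\]

\begin{prop}\label{prop:estimate}
If $r_0$ is small enough and \eqref{eq:boot} holds, then $\|rf\|\leq C\|Pf\|$ for every smooth function $f$ with compact support in the unit sphere bundle of $(B_2,\tilde g)$.
\end{prop}
\begin{proof}
Let $\Psi^\mu$ be the space of pseudodifferential operators of order $\mu$ on $S^{n-1}$. Call a family $E(b)$ \emph{small of order $\mu$} if $\delta^{-2}E$, and $\delta^{-3}H^\alpha E$ for each non-empty word $\alpha$, are bounded in $\Psi^\mu$, uniformly in $b$ and in the parameters.

In the normal coordinates given by $b$, the operator $\tilde L$ and the vectors $J_i(1)$ differ from the Euclidean Laplacian and from $e_i$ by $O(\delta^2)$ in every $C^k$ norm, and their $H$-derivatives are $O(\delta^3)$. Indeed, they are determined by $q$ and, through the Jacobi equation, by the components of $\tilde R$ in frames parallel along geodesics from $y$. A horizontal motion of $b$ moves these frames horizontally at rate $O(1)$ and rotates them at rate $O(\delta^2)$, so the assertion follows from \eqref{eq:sizes}. The Dirichlet-to-Neumann map of an operator close to the Laplacian on the unit ball belongs to $\Psi^1$ and depends smoothly on the coefficients, each seminorm of each derivative being controlled by finitely many $C^k$ norms. This is the usual parametrix construction \cite[Section 20.1]{Ho3}, \cite{LeU}: each term of the symbol is a smooth function of finitely many derivatives of the coefficients, and the remainder is given by a Dirichlet problem with smooth data. Hence $A_i-A_i^0$ is small of order $1$, where $A_i^0=(K_i^0)^*$ and $K_i^0$ applies $\partial_i$ to the Euclidean harmonic extension.

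Write $f=\sum_kf_k$ in spherical harmonics. Then $K_i^0f_{k+1}=(2k+n)(\theta_if_{k+1})_k$, so that $A_i^0f_k=(2k+n)(\theta_if_k)_{k+1}$. Also $\sum_i(K_i^0)^2=0$, so $\sum_i(A_i^0)^2=0$. It follows that
\begin{equation}\label{eq:split}
P=\Delta^H+2A+\sum_{|\alpha|\leq2}E_\alpha H^\alpha,\qquad\Delta^H=\sum_iH_i^2,\quad A=\sum_iA_i^0H_i.
\end{equation}
Here $E_\alpha$ is small of order $2-|\alpha|$, and is multiplication by a function of $b$ when $|\alpha|=2$.

The geodesic vector field $X=\sum\theta_iH_i$ splits as $X_++X_-$, where $X_\pm$ changes the degree by $\pm1$ and $X_+^*=-X_-$. With $j=2k+n$ we have $Af_k=jX_+f_k$ and $A^*f_k=-(j-2)X_-f_k$. The Pestov identity for functions of degree $k$ \cite[Section 3]{PSU}, written with the full horizontal gradient $Hf=(H_if)_i$, states that
\[
j\|X_+f_k\|^2=(j-4)\|X_-f_k\|^2+\|Hf_k\|^2-\big(\tilde R(\nabla_\theta f_k,\theta)\theta,\nabla_\theta f_k\big).
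\]
Together with \eqref{eq:curv}, it gives
\[
\|Af_k\|^2-\|A^*f_k\|^2\geq j\|Hf_k\|^2-4\|X_-f_k\|^2+jk(k+n-2)\|rf_k\|^2.
\]
Now $X_-f_0=0$, while $j\geq5$ and $\|X_-f_k\|\leq\|Hf_k\|$ for $k\geq1$. Moreover $\partial_nr^{2-n}\leq-r^{2-n}$, so an integration by parts in $y_n$ gives $\|rf_0\|\leq C\|Hf_0\|$. With $N=(1-\Delta_\theta)^{1/2}$, summation over $k$ yields
\begin{equation}\label{eq:Q}
Q:=\|N^{1/2}Hf\|^2+\|rN^{3/2}f\|^2\leq C\big(\|Af\|^2-\|A^*f\|^2\big).
\end{equation}

We claim that
\begin{equation}\label{eq:comm}
[P^*,P]f=4[A^*,A]f+\sum_{|\alpha|\leq3}E'_\alpha H^\alpha f,
\end{equation}
where $E'_\alpha$ is small of order $3-|\alpha|$, and the coefficient with $|\alpha|=0$ is $O(\delta^3)$ in $\Psi^3$. To see this, expand the commutator using \eqref{eq:split}. Apart from $4[A^*,A]$, there are three kinds of terms, each of total order at most three. The first contains a commutator of two scalar operators in $\theta$, at least one of them small. Since every term of $\Delta^H+2A$ contains an $H$, such a term is free of $H$ only if both operators are small, and it is then $O(\delta^4)$. The second contains an $H$-derivative of a coefficient, and is $O(\delta^3)$. The third contains some $[H_i,H_j]$. It is $O(\delta^4)$ unless it comes from $[\Delta^H,A]$ or its adjoint. In that case one $H$ remains, and falls either on $f$ or on $\tilde R$. This proves \eqref{eq:comm}.

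Put $\eta=\sup r^{1/2}$, so that $\delta^2\leq\eta r$ and $\delta^3\leq\eta r^2$, and put $Y^2=\sum_{i,j}\|N^{-1/2}H_iH_jf\|^2$. Integrating one $H$ by parts when $|\alpha|\geq2$, we find
\[
\sum_{|\alpha|\leq3}|(E'_\alpha H^\alpha f,f)|\leq C\eta(Q+Y^2).
\]
For $w=N^{-1/2}f$ we have
\[
Y^2=\|\Delta^Hw\|^2+\sum_j([H_j,\Delta^H]w,H_jw)\leq\|\Delta^Hw\|^2+CQ,
\]
and $\|\Delta^Hw\|\leq\|Pf\|+CQ^{1/2}+C\eta Y$ by \eqref{eq:split}. Thus $Y^2\leq C(\|Pf\|^2+Q)$ for small $\eta$. Since $([P^*,P]f,f)\leq\|Pf\|^2$, we deduce from \eqref{eq:Q} and \eqref{eq:comm} that $Q\leq C\|Pf\|^2+C\eta Q$. As $\eta\to0$ with $r_0$, the proposition follows.
\end{proof}

We fix $r_0$, small enough for the above and for the next proof. There is $\epsilon>0$, independent of $s,t_0,\ell$, such that the $\tilde g$-ball of radius $1/2$ about $y\in B_2$ contains $B(y,4\epsilon)$ whenever $s=1$ or $t(y)\geq1/2$. There is also $c_*>0$, independent of the same parameters, such that $m\geq c_*y_n$ in $\bar B_3$ whenever $s=1$ or $t\geq2t_0$. By Proposition~\ref{prop:thin}, and because $h$ vanishes to infinite order on $\{y_n=0\}$, we can fix $\ell$ so small that
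\begin{align}
|x-y|&\leq\epsilon&&\text{on }Z\cap(\bar B_3\times\bar B_3),\label{eq:thin}\\
|h|&\leq\tfrac12r^{(n+1)/2}&&\text{at the points of }\bar B_3\text{ where }m\geq c_*y_n.\label{eq:flat}
\end{align}
In particular \eqref{eq:boot} holds for $s=1$. Let $\Sigma$ be the convex set $B_2\cap\{t<1\}$.

\begin{prop}\label{prop:tube}
Suppose that \eqref{eq:boot} holds, and let $d$ be the distance of $\tilde g$. Then $d(x,y)<1$ for all $(x,y)\in Z\cap(\bar B_3\times\Sigma)$.
\end{prop}
\begin{proof}
Consider the maximum of $d$ over the compact set of $(x,y)\in Z$ with $x\in\bar B_3$, $y_n\geq0$ and $t(y)\leq1$. It is continuous in $s$, and less than $1$ for $s=1$ by \eqref{eq:thin}. Since \eqref{eq:boot} persists when $s$ is decreased, it is enough to show that the maximum cannot equal $1$.

If it does, it is attained at a point $z^0$ with $t(y^0)<1/2$, again by \eqref{eq:thin}. This is a local maximum point of $d$ on $Z$. By \eqref{eq:curv} and the first variation formula, $e\cdot\nabla d(z^0)<0$. By the second variation formula, the Hessian of $d$ is at least $\int_0^1(|J'|^2+r^2|J|^2)$, where $J$ is the Jacobi field with end values $v^\perp,w^\perp$. So \eqref{eq:hess} holds with $\kappa=r(y^0)^2/C$. The associated functions $\varphi_1,\varphi_2$ are weights for $\tilde g$, hence for $g$. The metric $g_2$ is conformal to the metric with inverse $\tilde g^{-1}+r^2h$. By \eqref{eq:sizes}, passing to this metric changes the sum in \eqref{eq:weight} by $O(r^2\delta)$, which is less than $\kappa$ for small $r_0$. So $\varphi_2$ is a weight for $g_2$, and Lemma~\ref{lem:nomax} gives a contradiction.
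\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Constants may now depend on $r_0$ and $\ell$, but not on $s$ or $t_0$. Suppose that \eqref{eq:boot} holds for some $s$. Let $y\in\Sigma$, and let $u$ be $g$-harmonic near the closed unit $\tilde g$-ball about $y$. By Proposition~\ref{prop:tube} we can define
\[
Tu(y)=-\int V(x,y)\,\Delta_g(\chi u)(x)\,dV_g(x),
\]
where $\chi$ is any cut-off function equal to $1$ near $\{x\in\bar B_3:(x,y)\in Z\}$ and supported where $u$ is harmonic. The value does not depend on $\chi$. Since $\chi$ can be kept fixed when $y$ varies slightly, $Tu$ is $g_2$-harmonic. Also $Tu=u$ for $y_n<0$. By unique continuation in $\Sigma$,
\begin{equation}\label{eq:reproduce}
T1=1,\qquad T\xi^k=\xi^k,\qquad Tu_\nu=u_\nu'.
\end{equation}

Green's formula expresses $Tu(y)$ through the Cauchy data of $u$ on the unit $\tilde g$-sphere, near which $V(\cdot,y)$ is smooth. Eliminating the normal derivative by the Dirichlet-to-Neumann map, we obtain smooth functions $f,f^0$ on the sphere bundle over $\Sigma$ such that
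\[
(\omega Tu)(y)=\int fU\,d\theta,\qquad(\omega u)(y)=\int f^0U\,d\theta,\qquad U=(\omega u)(\exp_yb\theta).
\]
Here $f^0$ is the Poisson kernel of $\tilde L$ at the centre of the ball. The traces $U$ are dense in $L^2(S^{n-1})$, as one sees by solving Dirichlet problems in slightly larger balls. Hence $f=f^0$ for $y_n<0$, and by \eqref{eq:P}
\[
Pf=0,\qquad Pf^0=\sum_jc_j\cdot\mathcal D^jf^0 .
\]

Let $\zeta$ be a smooth function of $t$, equal to $1$ for $t\leq1/2$ and to $0$ for $t\geq3/4$. Then $\zeta(f-f^0)$ has compact support over $\Sigma$, and
\[
P\big(\zeta(f-f^0)\big)=[P,\zeta](f-f^0)-\zeta\sum_jc_j\cdot\mathcal D^jf^0.
\]
By \eqref{eq:P}, $\mathcal D^jf^0$ represents the functional $U\mapsto\tilde\nabla^j(\omega u)(y)$. It is therefore bounded in $L^2(S^{n-1})$, by interior estimates. Since $dV_{\tilde g}=r^{-n}dV_g$, \eqref{eq:sizes} shows that the last term has bounded norm. The commutator term is supported where $1/2\leq t\leq3/4$ and $y_n\geq0$, and involves $f$ only through $f$ and $\mathcal Df$. These represent $(\omega Tu)(y)$ and its gradient. In that region $r$ is bounded below, and we may take $\nabla\chi$ supported in $2\epsilon\leq|x-y|\leq3\epsilon$. Only the values of $V$ on a fixed compact subset of $\mathcal O$ then enter, so this term has bounded norm too. Proposition~\ref{prop:estimate} gives
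\begin{equation}\label{eq:bound}
\|r\zeta(f-f^0)\|\leq C.
\end{equation}

By \eqref{eq:reproduce}, $Tu_\nu-u_\nu$ is unchanged if we subtract from $u_\nu$ its first order Taylor polynomial at $y$ in the coordinates $\xi$. What remains is $O(r^2)$ on the unit $\tilde g$-ball about $y$. Therefore
\[
|u'_\nu(y)-u_\nu(y)|\leq Cr(y)^2\|(f-f^0)(b,\cdot)\|_{L^2(S^{n-1})},
\]
and \eqref{eq:bound} shows that
\[
\int_{\Sigma\cap\{t<1/2\}}r^{-n-2}|u_\nu'-u_\nu|^2\,dy\leq C.
\]
We apply \eqref{eq:interp} to $u'_\nu-u_\nu$, with $|\alpha|\leq2$ and $k$ large. Since $p\geq2n+8$, we obtain from \eqref{eq:h-pairs}
\begin{equation}\label{eq:improved}
|h|\leq C_*r^{1/4}\,r^{(n+1)/2}\quad\text{where }y_n\geq0\text{ and }t\leq1/4,
\end{equation}
with $C_*$ independent of $s$ and $t_0$.

At a point of $\bar B_3$ not covered by \eqref{eq:flat} we have $0<y_n\leq t<2t_0$, and so $m<2c_*t_0$. We fix $t_0$ so small that $C_*r^{1/4}\leq1/2$ at all such points. Then \eqref{eq:flat} and \eqref{eq:improved} show that, whenever \eqref{eq:boot} holds, it holds with an extra factor $1/2$. The set of $s\geq1$ for which it holds is thus open and closed, and it contains $1$. So \eqref{eq:boot} holds for all $s$, and $h=0$ in $B_3\cap\{t<t_0\}$.
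\end{proof}

\begin{rem}
The map $F$ of Theorem~\ref{thm:main} is smooth on an open set of full measure, but need not be $C^1$. A piecewise affine change of variables, equal to the identity near $\partial\Omega$, can turn a constant conductivity into a discontinuous one with the same data. For the direct problem, \cite{BCT} allows sub-domains which are merely of class $C^0$, and we do not reach that generality. Proposition~\ref{prop:replace}(ii) holds for any open set, but the boundary determination in Proposition~\ref{prop:cross} needs a smooth piece of interface. We do not know whether Theorem~\ref{thm:main} holds for interfaces which are nowhere smooth.
\end{rem}

\end{document}
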